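\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\dt}{\tilde{d}}

\title{Replacement Paths and Distance Oracles for Minor-Free Digraphs\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed graph $H$, we give a randomized $n^{1+o(1)}$-time algorithm for the replacement-paths problem on $n$-vertex $H$-minor-free digraphs with nonnegative real weights. Near-linear algorithms were known for digraphs of bounded genus, but the best bound we know for an arbitrary excluded minor was $\Ot(n^{3/2})$. Our algorithm builds, in $n^{1+o(1)}$ time, an exact distance oracle with polylogarithmic query time. No truly subquadratic construction of such an oracle was known for weighted minor-free digraphs. The main step is a near-linear-time algorithm that removes the vortices of a digraph while preserving its distances. As further consequences, a shortest cycle through every vertex can be measured in $n^{1+o(1)}$ total time, and the $k$ shortest simple paths can be found in $k\cdot n^{1+o(1)}$ time.
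\end{abstract}

\section{Introduction}

Let $G$ be a digraph with nonnegative edge weights. We write $w(Q)$ for the weight of a path $Q$, write $Q[u,v]$ for its subpath from $u$ to $v$, and write $d_G(u,v)$ for the distance from $u$ to $v$. Given a shortest path $P$ from $r$ to $s$, the {\em replacement-paths problem} asks how the distance from $r$ to $s$ changes when one element of $P$ fails. It has two versions.
\begin{itemize}
\item The {\em edge version} asks for $d_{G-e}(r,s)$ for every edge $e$ of $P$.
\item The {\em vertex version} asks for $d_{G-v}(r,s)$ for every inner vertex $v$ of $P$.
\end{itemize}
The problem underlies Vickrey pricing~\cite{HS01} and the enumeration of shortest simple paths~\cite{RZ12}. The edge version has near-linear algorithms on planar digraphs~\cite{EPR10,KMW10,WN10} and on digraphs of bounded genus~\cite{EN11a}. These algorithms depend on an embedding. We obtain an almost-linear bound on every proper minor-closed class. A digraph is {\em $H$-minor-free} if its underlying undirected graph has no $H$ minor.

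\begin{theorem}\label{thm:rp}
Fix a graph $H$. Both versions of the replacement-paths problem on an $n$-vertex $H$-minor-free digraph with nonnegative real weights can be solved in $n^{1+o(1)}$ time with high probability.
\end{theorem}

Chechik and Nechushtan~\cite{CN20} reduced replacement paths to $O(n)$ distance queries in a modified graph. With separators~\cite{AST90} and the oracle of Djidjev~\cite{Dji96}, this takes $\Ot(n^{3/2})$ time on minor-free digraphs, and we know of no better earlier bound. To improve it we need an oracle that is fast to {\em build}. Karczmarz and Zheng~\cite{KZ25} gave an exact oracle for weighted $K_t$-minor-free digraphs with $O(n^{2-1/(4t-1)})$ space and $O(\log n)$ query time. They left open whether it can be constructed in subquadratic time. We prove the following.

\begin{theorem}\label{thm:oracle}
Fix a graph $H$. Given an $n$-vertex $H$-minor-free digraph with nonnegative real weights, one can build in $n^{1+o(1)}$ time and space a data structure that reports the exact distance between any two vertices in $\log^{O(1)}n$ time. The construction succeeds with high probability.
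\end{theorem}

Querying $d_G(v,u)$ for each edge $uv$ gives the weight of a shortest cycle through every vertex in $n^{1+o(1)}$ time. The $k$ shortest simple $rs$-paths reduce to $O(k)$ replacement-paths computations on subgraphs~\cite{RZ12}, so Theorem~\ref{thm:rp} finds them in $k\cdot n^{1+o(1)}$ time. Table~\ref{tab:results} summarizes the bounds.

\begin{table}[t]
\caption{Earlier bounds and ours for weighted digraphs. All oracles are exact and have polylogarithmic query time.}\label{tab:results}
\begin{center}\small
\begin{tabular}{|l||c|c||c|}
\hline
&planar&$K_t$-minor-free&$K_t$-minor-free (ours)\\
\hline\hline
replacement paths&$O(n\log n)$ \cite{WN10}&$\Ot(n^{3/2})$ \cite{CN20,Dji96}&$n^{1+o(1)}$\\
\hline
oracle construction&$n^{1+o(1)}$ \cite{MP26}&$\Ot(n^2)$ (all pairs)&$n^{1+o(1)}$\\
\hline
oracle space&$n^{1+o(1)}$ \cite{CGL23}&$O(n^{2-1/(4t-1)})$ \cite{KZ25}&$n^{1+o(1)}$\\
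\hline
\end{tabular}
\end{center}
\end{table}

\subsection{Technical overview}

A minor-free graph is glued in a tree-like way from surface graphs with a few apices and vortices~\cite{RS03}. We reduce distance queries in such a graph to distance queries in a planar graph. The tree and the apices are handled by standard means, and the genus by a short covering-space argument. The difficulty is to remove the vortices quickly, since a directed shortest path may enter and leave a vortex arbitrarily often.

Number the vertices at which a vortex meets the surface. A {\em star} consists of a dyadic interval of these positions and a hub vertex. It lets a path jump between any two positions of the interval through the hub. Stars on disjoint intervals can be drawn in the hole of the vortex without crossings. Suppose that every interval has polylogarithmically many stars, and that every shortest path can be traced on the surface with $O(1)$ jumps. Then polylogarithmically many surface graphs capture all distances.

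Good hubs depend on the weights, and we have no time to inspect all shortest paths. We therefore find the hubs by doubling. If paths with up to $2^i+1$ vortex vertices need at most $K+1$ jumps, then paths twice as long need at most $2K+1$. We bring this number back down one jump at a time. A path with many jumps has a long part that runs along the boundary, in the sense of homology, through ten intervals of a prescribed shape. Uniqueness of shortest paths lets us recover that part from one canonical query in one of the surface graphs. So only a few such parts need to be examined for each shape. They cross one another so often that $O(\log n)$ new hubs shorten all the relevant ones. A majority vote among three linear orders and one extremal choice find these hubs.

\subsection{Related work}

On general digraphs, Gotthilf and Lewenstein~\cite{GL09} solved the edge version in $O(mn+n^2\log\log n)$ time, where $m$ is the number of edges. The problem is subcubic-equivalent to all-pairs shortest paths~\cite{VW18}. On undirected graphs, both versions take $O(m+n\log n)$ time~\cite{MMG89,NPW03}.

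Charalampopoulos et al.~\cite{CGL23} gave almost optimal exact oracles for planar digraphs, and Mozes and Prigan~\cite{MP26} showed how to build them in almost-linear time. The exact oracles of Le and Wulff-Nilsen~\cite{LW24} and of Karczmarz and Zheng~\cite{KZ25} for minor-free digraphs rest on bounds on VC dimension. Abraham and Gavoille~\cite{AG06} handled vortices for approximate distances in undirected graphs.

We use three earlier algorithms as subroutines: the planar oracle~\cite{MP26}, the decomposition algorithm of Hajiaghayi and JafariRaviz~\cite{HJ26}, and the extension to surfaces~\cite{CCE13} of Klein's multiple-source shortest-paths algorithm~\cite{Kle05}. We also borrow several ideas. Reversing the path $P$ is due to Chechik and Nechushtan~\cite{CN20}. Balanced recursion on a tree decomposition is standard for distance queries (see, e.g.,~\cite{CZ00}). Finite parts of covering spaces were used by Kutz~\cite{Kut06} and, for digraphs, by Erickson~\cite{Eri11}. Homology signatures are from Erickson and Nayyeri~\cite{EN11b}.

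\subsection{Road map}

Section~\ref{sec:prelim} states the cited results and gives three reductions, after which only the vortices remain. Section~\ref{sec:vortex} removes the vortices and proves both theorems. Section~\ref{sec:conclude} has concluding remarks.

\section{Preliminaries}\label{sec:prelim}

Arithmetic on weights takes constant time. Constants may depend on $H$, and $\Ot(\cdot)$ hides a power of $\log n$ whose exponent may depend on $H$. Here $n$ is always the order of the input graph, even when we work on a smaller graph. Each randomized step fails with probability at most $n^{-c}$ for a constant $c$ of our choice, and we assume that none fails. The size $|G|$ counts vertices and edges. It is $O(n)$ for an $H$-minor-free graph.

Let $\Omega$ exceed the total weight of the input graph. When comparing the distances of two graphs, we regard every value of at least $\Omega$ as infinite. We may thus add edges of weight $\Omega$ freely, and we delete an edge by raising its weight to $\Omega$. In particular, we assume that each edge has an opposite edge, drawn on the same curve, and that embedded graphs are connected and cellularly embedded. To {\em break ties} is to add an independent random integer from $[1,n^{O(1)}]$, times an infinitesimal, to each weight. All weights then become positive, and all shortest paths become unique~\cite{MVV87}.

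A digraph is {\em $h$-embedded} if it comes with the following structure.
\begin{itemize}
\item A subgraph $G_0$ is drawn on a compact connected surface $\Sigma$ with Euler genus at most $h$ and at most $h$ boundary cycles. It meets the boundary only in vertices $x_1,\ldots,x_N$, called {\em ports}. The ports of each boundary cycle form a {\em block} of consecutive indices, in their cyclic order.
\item Each index $i$ has a {\em bag} $B_i\ni x_i$ of at most $h$ vertices. The members of bags are the {\em vortex vertices}. All other vertices belong to $G_0$, and the only vortex vertices in $G_0$ are the ports.
\item The bags containing any one vortex vertex form an interval within a block. Each edge outside $G_0$, called a {\em vortex edge}, joins two vertices of a common bag.
\end{itemize}
In a tree decomposition, an {\em adhesion set} is the intersection of two adjacent parts. The {\em torso} of a part is the subgraph it induces, with each incident adhesion set made into a clique.

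\begin{lemma}[{\cite[Theorem~2.1]{HJ26}}]\label{lem:decomp}
For each $H$ there is a constant $h$ for which the following can be computed in $n^{1+o(1)}$ time from an $n$-vertex $H$-minor-free graph: a tree decomposition of total size $O(n)$ with adhesion sets of size at most $h$, and, for each torso, at most $h$ vertices (the apices) together with an $h$-embedding of the rest of the torso.
\end{lemma}

\begin{lemma}[\cite{MP26}]\label{lem:planar}
An $m$-vertex planar digraph with nonnegative weights can be preprocessed in $m^{1+o(1)}$ time and space so that exact distances can be reported in $\log^{2+o(1)}m$ time.
\end{lemma}

\begin{lemma}[\cite{CCE13}]\label{lem:mssp}
Let $F$ be a digraph with nonnegative weights and unique shortest paths, embedded with bounded genus, and let $f$ be a face. Suppose that its edges carry bit vectors of constant length and that some vertices carry integer keys. After $\Ot(|F|)$ preprocessing time, the shortest path from any vertex of $f$ to any vertex supports these operations in $\Ot(1)$ time:
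\begin{enumerate}
\item report the weight and the vector sum of a subpath;
\item move, in either direction, to the next vertex, or to the nearest vertex that has a key outside a given range.
\end{enumerate}
\end{lemma}

The algorithm of~\cite{CCE13} runs through the shortest-path trees rooted on $f$ using $O(|F|)$ edge changes. Replaying the changes in a persistent dynamic tree~\cite{DSST89,ST83} gives the form stated here. On a non-orientable surface, we run it on the orientable double cover and use the nearer lift of the target.

A {\em partial cover} of $G$ is a weighted digraph $G^*$ with pairwise disjoint sets $C(v)\subseteq V(G^*)$ of {\em copies} of the vertices $v$ of $G$, such that
\[
d_G(u,v)\le\min\{d_{G^*}(x,y)\mid x\in C(u),\ y\in C(v)\}
\]
for all $u$ and $v$. It is a {\em cover} if equality always holds. It is {\em small} if $|G^*|=\Ot(|G|)$ and $|C(v)|=\Ot(1)$ for all $v$. A small cover of a small cover is a small cover. A disjoint union of partial covers is a cover if each pair $(u,v)$ attains equality in one of them.

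The {\em fan} of a vertex $a$ has a center and one leaf for each vertex $v$. The edges between that leaf and the center have weights $d_G(v,a)$ and $d_G(a,v)$. The fan is a planar partial cover, computable by two runs of Dijkstra's algorithm. It attains equality for every pair joined by a shortest path through $a$.

\subsection{A reduction for replacement paths}

Let $P=(v_0,\ldots,v_p)$, and let $\Lambda$ exceed the total weight of $G$. Obtain $G'$ from $G$ by replacing each edge $v_{i-1}v_i$ of $P$ with an edge $v_iv_{i-1}$ of weight zero, and by changing every other edge as follows. If its tail is $v_c$, add $\Lambda+w(P[v_0,v_c])$ to its weight. If its head is $v_d$, add $w(P[v_d,v_p])$. The underlying graph does not change. This is the reduction of~\cite{CN20} with a penalty $\Lambda$ that lets it handle vertex failures too.

\begin{lemma}\label{lem:rp}
Let $0\le a<b\le p$. If $d_{G'}(v_a,v_b)<2\Lambda$, then $d_{G'}(v_a,v_b)-\Lambda$ is the least weight of an $rs$-path of $G$ that avoids the edges and inner vertices of $P[v_a,v_b]$. Otherwise no such path exists.
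\end{lemma}

\begin{proof}
A {\em detour} is a path of $G$ from some $v_c$ with $c\le a$ to some $v_d$ with $d\ge b$ that has no edge and no inner vertex on $P$. Every $rs$-path of the required kind contains a detour $Q$. As $P$ is a shortest path, its weight is at least $w(P[v_0,v_c])+w(Q)+w(P[v_d,v_p])$. This sum is itself the weight of a path of the required kind, so it is less than $\Lambda$.

A path of $G'$ from $v_a$ to $v_b$ pays the penalty at least once. If it pays twice, its weight is at least $2\Lambda$. The paths that pay once are exactly those that go backward along $P$, take a detour, and go backward along $P$ again. The weight of such a path is $\Lambda$ plus the sum above.
\end{proof}

\subsection{A reduction for surfaces}

\begin{lemma}\label{lem:genus}
Given a digraph $G$ embedded on a closed surface of Euler genus $g=O(1)$, a small planar cover of $G$ can be computed in $\Ot(|G|)$ time.
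\end{lemma}

\begin{proof}
Assume $g\ge1$ and break ties. Extend a shortest-path tree to a tree--cotree decomposition~\cite{Epp03}. Let $X$ consist of the $g$ leftover edges and the tree paths from the root to their ends. Cutting the surface along $X$ gives a disk $D$. The {\em corners} of $X$ are the root, the ends of the leftover edges, and the vertices of degree at least three in $X$. They split $X$ into $\lambda=O(g)$ {\em seams}. Each seam is a leftover edge or a directed shortest path, and it gives two sides of $D$.

A {\em pattern} takes at most $2(2g+1)\lambda$ copies of $D$, each with the cut graph drawn on it, and glues some disjoint pairs of sides. The two sides of a pair must be the two different sides of one seam. There are $O(1)$ patterns. The graph of each pattern maps to $G$ preserving weights, so it is a partial cover. We output the fans of the corners and the graphs of all patterns that pass a planarity test. It remains to show that every shortest path $\pi$ avoiding the corners lifts to a planar pattern.

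Let $c_1,\ldots,c_m$ be the components of $\pi\cap X$, in their order on $\pi$. If $m=0$, one copy of $D$ suffices. Otherwise each $c_i$ lies in the interior of a seam. The components on one seam occur on $\pi$ in the reverse of their order on the seam, since otherwise uniqueness would force $\pi$ to follow the seam between two of them. A {\em gap} is a subpath of a seam between two components that are adjacent on it. For each $i$, therefore, at most $\lambda$ gaps join $\{c_1,\ldots,c_i\}$ to $\{c_{i+1},\ldots,c_m\}$.

For an interval $J=[i,j]$, let $R_J$ consist of the part of $\pi$ from $c_i$ to $c_j$ and the gaps with both ends in that part. Split $[1,m]$ greedily into maximal intervals $J_1,\ldots,J_q$ such that a regular neighborhood of each $R_{J_l}$ has Euler genus zero. The graphs $R_{J_1\cup J_2},R_{J_3\cup J_4},\ldots$ are disjoint, and their neighborhoods have positive Euler genus. Hence $q\le2g+1$. Let $R=\pi\cup R_{J_1}\cup\cdots\cup R_{J_q}$. The graphs $R_{J_l}$ are joined in a row by bridges, so a regular neighborhood of $R$ has Euler genus zero. At most $2g\lambda$ gaps are missing from $R$, so $R\cap X$ has at most $(2g+1)\lambda$ components.

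Consider the covering space associated with the image of the fundamental group of $R$. The graph $R$ and its neighborhood lift to it homeomorphically, and the lift generates its fundamental group. The $\mathbb{Z}_2$ intersection form vanishes on the neighborhood, hence on the whole covering space. So every compact subsurface of the covering space has Euler genus zero. The covering space is tiled by copies of $D$. Take the tiles met by the lift of $R$, and glue them only along the at most $(2g+1)\lambda$ lifted seams that it meets. This is a pattern whose interior embeds in the covering space. Its graph is therefore planar, and it contains a lift of $\pi$.
\end{proof}

\subsection{A reduction for torsos and apices}

\begin{lemma}\label{lem:tree}
Suppose that a small planar cover of any $h$-embedded digraph $T$ can be computed in $\Ot(|T|)$ time. Then, given the decomposition of Lemma~\ref{lem:decomp}, a small planar cover of $G$ can be computed in $\Ot(n)$ time.
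\end{lemma}

\begin{proof}
A torso with arbitrary weights has a small planar cover, namely a cover of the torso without its apices together with the fans of the apices.

We recurse on the decomposition tree. A call has a subtree and an induced subgraph $G_t$, where $t$ is a centroid of the subtree. The first call has the whole tree and the whole graph. Let $X_t$ be the set of vertices of $G_t$ in the part of $t$. Each component of the subtree minus $t$ gives a child call $t'$. Its graph $G_{t'}$ is induced by the vertices of $G_t-X_t$ in the parts of that component. The neighbors of $G_{t'}$ in $G_t$ lie in a set $S_{t'}\subseteq X_t$ contained in one adhesion set of $t$.

For each child, compute the distances to and from each vertex of $S_{t'}$ within $G[V(G_{t'})\cup S_{t'}]$. Let $T_t$ be $G[X_t]$ with an added edge of that distance for each ordered pair in each $S_{t'}$. Then $T_t$ is a weighted subgraph of the torso of $t$, and its distances agree with those of $G_t$. Take a small planar cover of $T_t$. For each $u\in V(G_{t'})$, each $y\in S_{t'}$, and each copy of $y$, attach to that copy a new leaf as a copy of $u$. Its two edges carry the computed distances between $u$ and $y$.

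The result is a planar partial cover of $G$. It attains equality for any pair joined by a shortest path that lies in $G_t$ and meets $X_t$, as one sees by splitting the path at its first and last vertices in $X_t$. Every path has this property for some $t$. Each vertex lies in $O(\log n)$ graphs $G_t$. So the union over all calls is a small planar cover, and the total time is $\Ot(n)$.
\end{proof}

\section{Removing vortices in near-linear time}\label{sec:vortex}

Our main technical result is the following.

\begin{lemma}\label{lem:main}
Let $h=O(1)$. Given an $h$-embedded digraph $G$, one can compute in $\Ot(|G|)$ time a small cover of $G$, each of whose components is embedded with Euler genus at most $h$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:rp} and~\ref{thm:oracle}]
Lemmas~\ref{lem:main} and~\ref{lem:genus} give the hypothesis of Lemma~\ref{lem:tree}. With Lemma~\ref{lem:decomp}, we obtain a small planar cover of the input graph in $n^{1+o(1)}$ time. Apply Lemma~\ref{lem:planar} to the cover, and answer a query by trying the $\Ot(1)$ pairs of copies. This proves Theorem~\ref{thm:oracle}. For Theorem~\ref{thm:rp}, build the oracle for the graph $G'$ of Lemma~\ref{lem:rp} and query all pairs $(v_a,v_{a+1})$ and $(v_a,v_{a+2})$.
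\end{proof}

For the rest of the section $G$ is $h$-embedded with at least one port, and $d=d_G$. We normalize $G$ as follows. Append dummy ports so that all blocks have the same size, a power of two. Add edges of weight $\Omega$ so that $G_0$ and $G$ are strongly connected and $G_0$ together with the boundary divides $\Sigma$ into disks. Move the $G_0$-edges of each port to a new interior vertex, joined to the port by zero-weight edges in both directions. Each port now has just one neighbor in $G_0$, and that neighbor is not a port. Finally, break ties. We use the constants
\[
a=164\cdot4^h,\qquad D=2a(a+1),\qquad K=h2^D,\qquad M=20K.
\]

Subsection~\ref{sub:routes} describes paths by stars and shows how to compute with short descriptions. Subsection~\ref{sub:flat} finds a regular part in every long description. Subsection~\ref{sub:hubs} uses these parts to shorten descriptions. Subsection~\ref{sub:proof} proves Lemma~\ref{lem:main}.

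\subsection{Stars, routes, and frames}\label{sub:routes}

The {\em dyadic intervals} are the blocks and the intervals obtained from them by repeated halving. They have $L=O(\log n)$ levels. A {\em star} $s$ is a pair $(I(s),y(s))$ of a dyadic interval and a vortex vertex, its {\em hub}. The star {\em lies in} $W$ if $I(s)\subseteq W$. Two stars {\em overlap} if their intervals intersect, in which case one interval contains the other.

We maintain a set of stars with at most $\eta=\Ot(1)$ stars per interval. It initially contains $(\{i\},u)$ for every $u\in B_i$. For each longer interval $I$, it also contains $(I,u)$ for every $u$ in the bag of the last index of the left half of $I$. Each vortex vertex $u$ is given a {\em home} $i$ with $u\in B_i$, the home of $x_i$ being $i$. We identify $u$ with the star $(\{i\},u)$.

Every ordered pair of overlapping stars has a {\em label} $\delta(s,s')\ge d(y(s),y(s'))$. There are $\Ot(|G|)$ such pairs. Initially the label is zero if the hubs are equal, and otherwise it is the weight of the lightest vortex edge from $y(s)$ to $y(s')$. If there is no such edge, it is the total weight of $G$. Labels only decrease.

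An {\em arc} is a path of $G_0$ between two distinct ports. Its inner vertices are not ports. A {\em tour} with $m$ steps is a sequence of stars $t_0,\ldots,t_m$ in which each step is an arc or a {\em link}. A link joins two overlapping stars, and its weight is their label. A {\em route} with $k$ arcs from $u$ to $v$ is a tour of the form
\[
u,\ s_0,\ A_1,\ s_1,\ \ldots,\ A_k,\ s_k,\ v,
\]
where $u$ and $v$ are vortex vertices and the stars $s_0,\ldots,s_k$ are pairwise non-overlapping. Each arc $A_i$ runs from a port of $I(s_{i-1})$, the {\em exit} of $s_{i-1}$, to a port of $I(s_i)$, the {\em entry} of $s_i$. All other steps are links, so there are $3k+2$ steps.

A tour between vortex vertices $u$ and $v$ has weight at least $d(u,v)$. It is {\em exact} if equality holds. In that case, by uniqueness, its hubs and arcs appear in order on the shortest path from $u$ to $v$.

A {\em frame} $F$ is given by a set of stars whose intervals partition the indices. It consists of $G_0$ and one vertex for each of these stars. A star $s$ is joined to each port $x$ of $I(s)$ by edges of weights $\delta(s,x)$ and $\delta(x,s)$. Drawing the stars in the holes of $\Sigma$ embeds $F$ with Euler genus at most $h$, with all stars on at most $h$ faces. So Lemma~\ref{lem:mssp} applies to $F$ and to its reverse, with the stars as sources. Among paths of $F$ of equal weight we prefer those with fewer stars, and we then break ties again. A path of $F$ between two stars alternates between stars and arcs.

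Whenever the set of stars changes, we choose a family $\mathcal F$ of $\Ot(1)$ frames such that {\em any $M+1$ or fewer pairwise non-overlapping stars belong to a common frame}. To sample a frame, start at the blocks. Stop at each interval with probability $1/L$, or always if it is a singleton, and otherwise recurse on both halves. On stopping, choose a star of the interval uniformly. A given set of at most $M+1$ non-overlapping stars is chosen with probability at least $(eL\eta)^{-M-1}$. There are polynomially many such sets, so $\Ot(1)$ samples suffice.

\begin{lemma}\label{lem:close}
In $\Ot(|G|)$ time one can decrease the labels and build a data structure that returns, in $\Ot(1)$ time, a value $\dt(u,v)\ge d(u,v)$ for any vortex vertices $u$ and $v$, with the following guarantee. Suppose that a tour from $u$ to $v$ has at most $M$ steps, has $k$ arcs, and has weight $\omega$ under the old labels. Then $\dt(u,v)\le\omega$, and some route from $u$ to $v$ with at most $k$ arcs has weight at most $\omega$ under the new labels.
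\end{lemma}

\begin{proof}
Call a tour {\em reduced} if $t_i$ and $t_j$ do not overlap whenever $j\ge i+2$. If two consecutive steps of a reduced tour are links, then the interval of the middle star properly contains the intervals of the other two. So three consecutive steps cannot all be links. A run of links between two vortex vertices thus has exactly two links, or else stays at a single index. In the latter case we take its first vertex as its star and pad the run with links $(s,s)$ of weight zero. In this way every reduced tour between vortex vertices becomes a route.

One {\em round} performs the following relaxations in $\Ot(|G|)$ time.
\begin{enumerate}
\item For pairwise overlapping stars $s,s',s''$, lower $\delta(s,s'')$ to $\delta(s,s')+\delta(s',s'')$ if this is smaller.
\item For each $F\in\mathcal F$, each star $s$ of $F$, and each port $x$ of $I(s)$, lower $\delta(s,x)$ to $d_F(s,x)$ and $\delta(x,s)$ to $d_F(x,s)$ if these are smaller.
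\end{enumerate}
Labels remain upper bounds on distances. We claim that, for $m\le M$, after $2^m$ rounds the label $\delta(t_0,t_m)$ is at most the original weight of any $m$-step tour whose ends overlap.

This is clear for $m\le1$. Suppose that a proper subtour with at least two steps has overlapping ends. By induction, it can be replaced by a link after $2^{m-1}$ rounds, and $2^{m-1}$ more rounds handle the shorter tour. So assume that all proper subtours are reduced. By symmetry, assume $I(t_m)\subseteq I(t_0)$.

If the last step is a link, then $t_{m-1}$ overlaps $t_0$. Hence $m=2$, and the first relaxation applies.

Otherwise $t_m$ is a port. If the first step is also an arc, then $t_0=t_m$ and the label is zero. So let the first step be a link. The second step is not a link, for then $I(t_1)\supset I(t_0)$ and $t_1$ would overlap $t_m$. Thus $t_1$ is a port of $I(t_0)$. The stars used between consecutive arcs overlap neither $t_0$ nor one another. Some frame contains all of them and $t_0$, and the tour gives a walk in that frame. So the second relaxation applies, and the claim follows.

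We perform $2^M$ rounds. Now traverse a given tour from $u$ to $v$. Whenever a later star of the tour overlaps the current one, take a link to the last such star. Otherwise take the next arc. This yields a reduced tour with no more arcs. By the claim, its new weight is at most $\omega$. It is the required route. Finally, let
\[
\dt(u,v)=\min_{F\in\mathcal F}\ \bigl(\delta(u,s)+d_F(s,s')+\delta(s',v)\bigr),
\]
where $s$ and $s'$ are the stars of $F$ that overlap $u$ and $v$. Some frame contains all stars of the route, so $\dt(u,v)\le\omega$.
\end{proof}

\subsection{Flat pieces of long routes}\label{sub:flat}

A {\em piece} $\sigma$ is a path of a frame between two distinct stars that lie in the same block. Its {\em base} is the interval of indices between its first and last ports. Each inner star has a {\em span}, the interval of indices between its entry and exit. Let $B(\sigma)$ be the union of the bags $B_i$ over all arc ends $x_i$ of $\sigma$.

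The arcs of $\sigma$, together with the boundary segments of its base and spans, form a cycle over $\mathbb{Z}_2$. We call $\sigma$ {\em flat} if this cycle is the boundary of a set of faces of $\Sigma$.

The group $H_1(\Sigma;\mathbb{Z}_2)$ has dimension at most $2h$. A tree--cotree decomposition gives, in linear time, a {\em signature} in $\mathbb{Z}_2^{2h}$ for each edge and boundary segment, such that a cycle is a boundary if and only if its signatures sum to zero~\cite{Epp03,EN11b}. We store prefix sums of the signatures along each block. Flatness can then be tested in constant time from the signatures of $O(1)$ arcs.

\begin{lemma}\label{lem:sep}
Let $\sigma$ be a flat piece in a frame $F$. The vertices of $F$ that are not on $\sigma$ can be classified as inside or outside $\sigma$ so that the following hold.
\begin{enumerate}
\item A port is inside if and only if its index belongs to an odd number of the intervals formed by the base and the spans. A star is inside if and only if it lies in the base.
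\item Every path of $F$ between an inside vertex and an outside vertex meets $\sigma$.
\item Every path of $G$ between an inside vertex of $G_0$ and an outside vertex of $G_0$ meets $B(\sigma)$ or an arc of $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be a set of faces bounded by the cycle of $\sigma$. At a vertex of $G_0$ that is on no arc, either all incident faces are in $R$ or none is. Call the vertex inside in the first case. Two such vertices that are adjacent in $G_0$ share a face, so they are on the same side. A boundary segment borders only one face, which gives the rule for ports.

By that rule, all ports in an interval of indices without arc ends are on the same side. This applies to the interval of a star not on $\sigma$, and we put the star on that side. Its interval misses every span, which gives the rule for stars and proves the second statement.

It also applies to the interval of bags containing a vortex vertex not in $B(\sigma)$, and we put that vertex on the corresponding side. The ends of a vortex edge share a bag. If neither is in $B(\sigma)$, they are therefore on the same side. The third statement follows.
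\end{proof}

A {\em type} consists of a dyadic interval $W$ and intervals $Z_0,\ldots,Z_9$. Here $Z_0$ and $Z_1$ are the left and right halves of $W$. The intervals $Z_2,\ldots,Z_9$ are the right halves of eight increasingly large dyadic intervals, each containing $W$ in its left half. Thus $Z_0,\ldots,Z_9$ are disjoint and ordered from left to right. Each $W$ has $O(\log^8n)$ types.

All our notions can be applied after reversing the order of the indices, reversing all edges, or both. We call these the four {\em orientations}. If a path $\rho$ of a frame has distinguished stars $z_j$, we write $\rho_{j,l}$ for its piece from $z_j$ to $z_l$.

\begin{lemma}\label{lem:pattern}
Let $\rho$ be a path of a frame between two stars, with more than $K$ arcs. In some orientation, there are a type and stars $z_0,\ldots,z_9$, in this order on $\rho$, such that $z_j$ lies in $Z_j$ for every $j$, all pieces $\rho_{j,l}$ are flat, and one of the following holds.
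\begin{enumerate}
\item[(a)] The star $z_1$ is the last star of $\rho$ that lies in $W$.
\item[(b)] Some star of $\rho$ after $z_9$ lies in $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an arc end $x$ of $\rho$, add the signatures of the arcs and spans of $\rho$ before $x$ to the signature of the boundary from the start of its block to $x$. The entry and exit of a star $z$ get the same value, which we call $\varphi(z)$. A piece of $\rho$ is flat exactly when its end stars have the same value. There are at most $4^h$ values.

Some block contains more than $2^D$ stars of $\rho$. Let $U_D$ be the smallest dyadic interval containing them. For $j=D,\ldots,1$, choose a half of $U_j$ with at least half of its stars, and let $U_{j-1}$ be the smallest dyadic interval containing those stars. Let $Y_j$ be the other half of $U_j$. It contains a star of $\rho$. Call $j$ {\em late} if the last star of $\rho$ in $U_j$ lies in $Y_j$, and {\em early} if the first one does.

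Suppose that at least $a$ indices are late. For each of them, take the last star in $U_j$. These stars occur on $\rho$ in order of increasing $j$. Choose ten with the same value of $\varphi$ whose intervals $Y_j$ are all right halves or all left halves. By symmetry, assume right halves. Let their indices be $j_0<\cdots<j_9$. Taking $W=U_{j_1}$ and $Z_l=Y_{j_l}$ for $l\ge1$ gives~(a). If at least $a$ indices are early, reverse the edges and do the same.

Otherwise, since $D=2a(a+1)$, there are $a$ consecutive indices that are neither late nor early. Take any star from each of their intervals $Y_j$. At least $82$ of these agree in side and in $\varphi$. By the Erd\H{o}s--Szekeres theorem, ten of them occur monotonically on $\rho$. Choose the orientation so that they occur in order of increasing $j$ and lie in right halves, and define the type as before. No index from $j_0$ to $j_9$ is late. So the last star in $U_{j_9}$ lies in $U_{j_0}\subseteq W$, which gives~(b).
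\end{proof}

\subsection{Saving one arc}\label{sub:hubs}

A family $\Pi$ of shortest paths between vortex vertices is {\em closed} if it contains every subpath of a member whose ends are vortex vertices. It has {\em depth} $k$ if the ends of each member are joined by an exact route with at most $k$ arcs. The algorithm of the next lemma does not know $\Pi$.

\begin{lemma}\label{lem:save}
In $\Ot(|G|)$ time one can add $O(\log^9n)$ stars per interval and decrease the labels so that every closed family of depth $k$, where $K<k\le2K$, comes to have depth $k-1$.
\end{lemma}

Compute $\dt$ by applying Lemma~\ref{lem:close} to a copy of the labels. The frames in this subsection use the current, unchanged labels. We carry out the construction below in all four orientations.

A {\em candidate} for a type is a path $\sigma$ of a frame in $\mathcal F$, with at most $2K$ arcs and with distinguished stars $z_1,\ldots,z_8$ in this order, that has the following properties.
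\begin{itemize}
\item It starts at $z_1$ and ends at $z_8$, and $z_j$ lies in $Z_j$ for every $j$.
\item All pieces $\sigma_{j,l}$ are flat.
\item Its first port $e$ and last port $f$ satisfy $w(\sigma[e,f])\le\dt(e,f)$.
\end{itemize}
Since $z_j$ lies in $Z_j$, any star of the frame whose interval meets $Z_j$ lies in $Z_j$. The same holds for $W$. A candidate is stored as its list of stars, arc ends, arc weights, and arc signatures.

\begin{lemma}\label{lem:list}
In $\Ot(|G|)$ total time one can list $\Ot(1)$ candidates for each type, with the following guarantee. Suppose that the part $\rho$ of an exact route from its first star to its last has at most $2K$ arcs and is a shortest path of a frame in $\mathcal F$. If its stars $z_0,\ldots,z_9$ are as in Lemma~\ref{lem:pattern}, then $\rho_{1,8}$ is listed for their type.
\end{lemma}

\begin{proof}
For each type and each frame $F\in\mathcal F$, let $\alpha$ be the star of $F$ whose interval contains the last index of $Z_0$. Let $\beta$ be the star whose interval contains the first index of $Z_9$. Let $Q$ be the shortest path of $F$ from $\alpha$ to $\beta$. Using Lemma~\ref{lem:mssp}, find the first star $\gamma$ on $Q$ that does not lie in $W$, and extract up to $2K$ stars on each side of it. Try all choices of eight distinguished stars in this window, and list the candidates that result. This takes $\Ot(1)$ time per type.

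Let $F$ be the frame of $\rho$. By Lemma~\ref{lem:sep}, $\alpha$ is on or inside $\rho_{0,1}$, while $\beta$ is on or outside it. So $Q$ meets $\rho_{0,1}$, say for the first time at $q$. The stars of $Q$ before $q$ are inside $\rho_{0,1}$, so they lie in $W$.

The piece $\rho_{0,1}$ is disjoint from $\rho_{8,9}$ and contains $z_0$, which is outside $\rho_{8,9}$. Hence $q$ is outside $\rho_{8,9}$. Since $\beta$ is on or inside $\rho_{8,9}$, the path $Q$ later meets $\rho_{8,9}$ at some vertex $q'$.

By uniqueness, $Q[q,q']=\rho[q,q']$, and this path contains $\rho_{1,8}$. It also contains $\gamma$, since $z_2$ does not lie in $W$. Thus $\rho_{1,8}$ is within the window. It is a candidate because it is part of an exact route and $\dt\ge d$.
\end{proof}

Fix a type. We choose its new hubs from the listed candidates in two steps.

\medskip\noindent{\em Step 1.} For $j\in\{3,5,7\}$, let $\kappa_j(\sigma)$ be the smallest index in $Z_j$ of an arc end of $\sigma_{j-1,j+1}$. Say that $\sigma$ {\em dominates} $\sigma'$ if $\kappa_j(\sigma')\le\kappa_j(\sigma)$ for at least two of the three values of $j$. Each candidate dominates itself, and of any two candidates one dominates the other. So every nonempty set of candidates has a member dominating at least half of the set. Greedily choose $O(\log n)$ candidates that together dominate all listed ones. Let $T$ be the union of their sets $B(\sigma)$.

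\medskip\noindent{\em Step 2.} Let $t\in T$. Call a candidate $\sigma$ {\em $t$-tight} if no inner star of $\sigma_{1,2}$ lies in $W$ and
\begin{equation}\label{eq:tight}
w(\sigma[e,f])+\dt(f,t)\le\dt(e,t),
\end{equation}
where $e$ and $f$ are the first and last ports of $\sigma_{1,2}$. For each $t$ that has a listed $t$-tight candidate, choose one whose port $e$ has the smallest index. Let $T'$ be the union of the sets $B(\sigma)$ of the chosen candidates.

\medskip
For every $y\in T\cup T'$, add the star $(W,y)$. This adds $O(\log n)$ stars per type. For every star $s$ that overlaps it, set the two labels between them to $\dt(y,y(s))$ and $\dt(y(s),y)$, unless smaller labels are already present. When all types are done, resample $\mathcal F$ and apply Lemma~\ref{lem:close}. The total time is $\Ot(|G|)$.

\begin{proof}[Proof of Lemma~\ref{lem:save}]
Let $\Pi$ be closed of depth $k$, and let $\pi\in\Pi$. By Lemma~\ref{lem:close}, $\dt(u,v)=d(u,v)$ for any vortex vertices $u$ and $v$ in this order on $\pi$.

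We also need to splice $\pi$ into candidates. Let $\sigma$ be a candidate with first port $e$ and last port $f$. Let $z$ be an inner vertex of an arc of $\sigma$ that is also on $\pi$. For a vortex vertex $t$ after $z$ on $\pi$, we have
\begin{equation}\label{eq:splice1}
\dt(e,t)\le w(\sigma[e,z])+d(z,t).
\end{equation}
If $z'$ is an inner vertex of a later arc of $\sigma$ and comes after $z$ on $\pi$, then
\begin{equation}\label{eq:splice2}
\dt(e,f)\le w(\sigma[e,z])+d(z,z')+w(\sigma[z',f]).
\end{equation}
To see this, consider the subpath of $\pi$ being spliced in. If it has vortex vertices, replace its part between the first and the last of them by an exact route with at most $2K$ arcs. What remains of the subpath lies in $G_0$. With the adjoining parts of the arcs of $\sigma$, it forms at most two walks of $G_0$ between ports. Each such walk contains an arc with the same ends, or is closed and can be dropped. We obtain a tour with at most $M$ steps, and Lemma~\ref{lem:close} gives both inequalities.

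Take an exact route for $\pi$ with at most $k$ arcs, and a frame in $\mathcal F$ containing its stars. Replace the part from its first star to its last by the shortest path $\rho$ of that frame. The route remains exact. It gains no arcs, since ties favor fewer stars. If $\rho$ has fewer than $k$ arcs, we are done. Otherwise take the orientation, the type, and the stars $z_0,\ldots,z_9$ from Lemma~\ref{lem:pattern}. By Lemma~\ref{lem:list}, $\rho_{1,8}$ is listed. From now on, $z_j$ denotes a star of $\rho$.

\medskip\noindent{\em Claim 1. The path $\pi$ contains a vertex $t\in T$ between the exit of $z_2$ and the entry of $z_8$, inclusive.}

Let $\sigma$ be a candidate chosen in Step~1 that dominates $\rho_{1,8}$, with witnesses $j<l$. Let $p$ and $p'$ be the ports with indices $\kappa_j(\rho_{1,8})$ and $\kappa_l(\rho_{1,8})$. They occur in this order on $\pi$, within the stated range. Write $\sigma'=\sigma_{j-1,j+1}$ and $\sigma''=\sigma_{l-1,l+1}$. Assume for a contradiction that $\pi[p,p']$ avoids $B(\sigma)$.

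Then $p$ is not an arc end of $\sigma$, so its index is less than $\kappa_j(\sigma)$. This index is in $Z_j$, which is contained in the base of $\sigma'$. It is in no span of $\sigma'$, because a span that meets $Z_j$ has both ends in $Z_j$. Thus $p$ is inside $\sigma'$. In the same way, $p'$ is inside $\sigma''$.

The part of $\sigma$ strictly before $\sigma''$ starts at a star in $Z_1$, which is outside $\sigma''$. So all of that part is outside $\sigma''$, including the arcs and inner stars of $\sigma'$. In particular, no inner star of $\sigma'$ lies in $Z_l$. The index of $p'$ is therefore in neither the base nor a span of $\sigma'$, and $p'$ is outside $\sigma'$.

By Lemma~\ref{lem:sep}, $\pi[p,p']$ meets an arc of $\sigma'$ at a vertex $z$. As $z$ is outside $\sigma''$, the path $\pi[z,p']$ meets an arc of $\sigma''$ at a vertex $z'$. Neither vertex is an arc end. The last condition on candidates and~(\ref{eq:splice2}) give $w(\sigma[z,z'])\le d(z,z')$. By uniqueness, the ports of $\sigma[z,z']$ lie on $\pi[z,z']$. The first of them belongs to $B(\sigma)$, a contradiction. This proves Claim~1.

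\medskip\noindent{\em Claim 2. In case~(a) of Lemma~\ref{lem:pattern}, $\pi$ contains a vertex of $T'$ between the exit $p$ of $z_0$ and the exit $p'$ of $z_1$, inclusive.}

Take $t$ from Claim~1. It comes after the entry of $z_2$ on $\pi$. So $\rho_{1,8}$ satisfies~(\ref{eq:tight}), and by~(a) it is $t$-tight. Let $\sigma$ be the candidate chosen for $t$ in Step~2, and let $e$ and $f$ be the first and last ports of $\sigma_{1,2}$. Assume for a contradiction that $\pi[p,p']$ avoids $B(\sigma)$.

By the choice of $\sigma$, the index of $e$ is less than that of $p'$. The base of $\sigma_{1,2}$ runs from $e$, in $Z_1$, to $f$, in $Z_2$, and no span of $\sigma_{1,2}$ meets $W$. Hence $p'$ is inside $\sigma_{1,2}$ and $p$ is outside. So $\pi[p,p']$ contains an inner vertex $z$ of an arc of $\sigma_{1,2}$. Inequalities~(\ref{eq:tight}) and~(\ref{eq:splice1}) give
\[
w(\sigma[z,f])+\dt(f,t)\le d(z,t).
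\]
By uniqueness, the rest of that arc, from $z$ onward, is an initial part of $\pi[z,t]$. The port $p'$ lies on $\pi[z,t]$, and an arc has no inner ports. So the arc ends at or before $p'$. Its end belongs to $B(\sigma)$, a contradiction. This proves Claim~2.

\medskip
In case~(a), let $p$ and $p'$ be as in Claim~2. In case~(b), let $p$ be the exit of $z_0$, and let $p'$ be the entry of a star after $z_9$ that lies in $W$. In both cases, $p$ and $p'$ are ports of $W$, and $\rho[p,p']$ contains an arc. By Claim~2 or Claim~1, respectively, $\pi[p,p']$ contains a vertex $y\in T\cup T'$. The links from $p$ to $(W,y)$ and from $(W,y)$ to $p'$ have weights $d(p,y)$ and $d(y,p')$. Substituting them for $\rho[p,p']$ gives an exact tour with at most $k-1$ arcs and at most $M$ steps. The final application of Lemma~\ref{lem:close} turns it into an exact route with at most $k-1$ arcs.
\end{proof}

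\subsection{Proving Lemma~\ref{lem:main}}\label{sub:proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $\Pi_i$ be the family of shortest paths between vortex vertices that contain at most $2^i+1$ vortex vertices. It is closed. We arrange, for $i=0,1,\ldots,\lceil\log_2|G|\rceil$ in turn, that $\Pi_i$ has depth $K$.

A path of $\Pi_0$ is a single vertex, an arc, or a vortex edge $uv$. In the last case, let $I$ be the smallest dyadic interval containing the homes of $u$ and $v$. If $I$ is a singleton, the link from $u$ to $v$ is an exact tour. Otherwise, the bags containing $u$ or $v$ form an interval that meets both halves of $I$. So $(I,u)$ or $(I,v)$ is an initial star, and the two links through it form an exact tour. After one application of Lemma~\ref{lem:close}, $\Pi_0$ has depth $1$.

Suppose that $\Pi_i$ has depth $K$. A path of $\Pi_{i+1}$ is a concatenation of two paths of $\Pi_i$. It therefore has an exact tour with at most $2K$ arcs and at most $12K+4\le M$ steps. After an application of Lemma~\ref{lem:close}, $\Pi_{i+1}$ has depth $2K$. After $K$ applications of Lemma~\ref{lem:save}, it has depth $K$.

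Altogether we apply Lemma~\ref{lem:save} $O(\log n)$ times. Thus $\eta=O(\log^{10}n)$ throughout, and the total time is $\Ot(|G|)$. At the end, any two vortex vertices are joined by an exact route with at most $K$ arcs.

The cover is the disjoint union of the frames in $\mathcal F$, each extended as follows. For each vortex vertex $u$, attach a new leaf to the star $s$ that overlaps $u$, using edges of weights $\delta(u,s)$ and $\delta(s,u)$. This leaf is the copy of $u$ in that frame. Every other vertex of $G$ belongs to $G_0$ and is its own copy. The result is a small partial cover whose components have Euler genus at most $h$.

Consider a shortest path from $u$ to $v$. If it has no vortex vertex, it lies in every frame. Otherwise let $x$ and $x'$ be its first and last vortex vertices. Some frame contains the stars of an exact route from $x$ to $x'$. If $u=x$, the leaf of $u$ is joined to the first star of the route by an edge of the required weight. If $u\ne x$, the path from $u$ to $x$ lies in $G_0$, and $x$ is a port joined to that star by an edge of the required weight. The end at $v$ is symmetric. So this frame has a walk of weight $d(u,v)$ between the copies of $u$ and $v$, and the union is a cover.
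\end{proof}

\section{Concluding remarks}\label{sec:conclude}

Negative weights can be allowed if there is no negative cycle. Reweighting by the distances from an added source makes all weights nonnegative and preserves shortest paths in every subgraph. For integer weights of at least $-U$, where $U\ge2$, these distances can be computed in $\Ot(n\log U)$ time~\cite{BNW22}. Both theorems then hold with this additional term.

The $n^{o(1)}$ factor in our bounds comes only from Lemmas~\ref{lem:decomp} and~\ref{lem:planar}. All other steps take $\Ot(n)$ time, so near-linear versions of those two results would make both theorems near-linear.

Our algorithm is Monte Carlo, and the exponent of the logarithm, including the one in the query time, is a very large function of $H$. We do not know how to make that exponent independent of $H$. We also do not know a deterministic algorithm, since Lemma~\ref{lem:save} relies on unique shortest paths.

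\end{document}
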